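\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\prank}{\operatorname{rank}_{\mathrm{psd}}}
\newcommand{\nnzc}{\operatorname{nnzc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the hardness of approximating the positive semidefinite rank
via bounded column-sparse factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

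\begin{document}
\maketitle

\begin{abstract}
The positive semidefinite (psd) rank of a nonnegative matrix measures the size
of semidefinite lifts and the dimension needed to generate a correlation
quantumly. Computing it exactly is known to be hard, but it has remained open
whether it is hard to approximate, even within a constant factor. In this
paper, we prove that the psd rank of an $n\times n$ matrix cannot be
approximated within $n^{1/300}$ in polynomial time unless
$\mathrm{NP}=\mathrm{ZPP}$. Since the ratio $n$ is trivial, this determines
the approximability up to the constant in the exponent. We start from an affine
rank minimization problem with a polynomial gap and encode it by random tables.
A factorized solution needs to store one table for each of its nonzero columns.
Further, by penalizing bounded factors, we show that a psd factorization of
size $O(S)$ can store and retrieve $S^4$ bits. A counting argument shows that
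this capacity is optimal up to a logarithmic factor, so the gap passes to the
psd rank. Finally, we extend the hardness to Hermitian factorizations and to
the column-sparse regularized least squares model for psd factorization.
\end{abstract}

\section{Introduction}

Positive semidefinite factorization represents the entries of a nonnegative
matrix as inner products of psd matrices. When it is applied to the slack
matrix of a polytope, the least size of the factors equals the least size of a
semidefinite lift \cite{GPT,FMPTW}. When it is applied to a joint probability
distribution, the least size of Hermitian factors determines how many qubits
two parties must share to sample from it \cite{JSWZ}. These applications have
made the psd rank a basic quantity in conic optimization and quantum
information; see the survey \cite{FGPRT}.

Let $M\in\R_+^{n\times n}$, and let $\mathbb{S}^s_+$ be the cone of real psd
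matrices of order $s$. The psd rank of $M$ is
\begin{equation}\label{psd}
\prank(M):=\min\big\{s:\ M_{ij}=\langle A_i,B_j\rangle\text{ for some }
A_1,\ldots,A_n,B_1,\ldots,B_n\in\mathbb{S}^s_+\big\}.
\end{equation}
The computational complexity of \eqref{psd} was raised in \cite{FGPRT}. Shitov
proved that deciding $\prank(M)\le s$ is complete for the existential theory of
the reals \cite{Shitov17}, and that it takes polynomial time for fixed $s$
\cite{Shitov18}. In practice, factorizations are computed by local methods
without a guarantee on their size \cite{VGG}. Exact hardness results are also
available for nonnegative factorization \cite{Vavasis,Vandaele}, and the
complexity of entrywise power factorization is studied in \cite{GSSV}.

For most applications, a factorization of nearly minimal size would suffice.
This leads to the question whether \eqref{psd} admits a polynomial-time
algorithm with a constant, or at least subpolynomial, approximation ratio. As
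far as we know, no constant ratio has been excluded under a worst-case
assumption on NP. The Boolean rank is hard to approximate within
$n^{1-\varepsilon}$ \cite{CHHK}, but it depends only on the zero pattern, and
the zero pattern never certifies a psd rank above the ordinary rank
\cite{LeeTheis}. The gaps known for low-rank completion \cite{ChawinHaviv}
use missing entries, whereas every entry in \eqref{psd} is prescribed.

Our approach has parallels with the treatment of rank regularization by Li, Bian and
Toh \cite{LBT}. They measure rank by the number $\nnzc$ of nonzero columns in a
factorization, and restrict the factors to a bounded set. The bound then
allows a penalty of finite slope to replace a discrete condition. Problem
\eqref{psd} has a column-sparse form of this kind. Partition a matrix of order
$n^2$ into blocks of order $n$, and let $\Phi$ map it to the $n\times n$ matrix
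of the squared Frobenius norms of its blocks. Then
\begin{equation}\label{col}
\prank(M)=\min\Big\{\tfrac12\big(\nnzc(U)+\nnzc(V)\big):\
U,V\in\R^{n^2\times n},\ \Phi(UV^\top)=M\Big\}.
\end{equation}
For noisy data, the corresponding regularized model is
\begin{equation}\label{reg}
\min_{U,V\in\R^{n^2\times n}}\ \|\Phi(UV^\top)-M\|_F^2
+\lambda\big(\nnzc(U)+\nnzc(V)\big).
\end{equation}

In \cite{LBT}, column counting and bounded penalization serve to design
algorithms. Here we reduce to \eqref{psd} the rank minimization problem
\begin{equation}\label{arm}
\min\ \rank(X),\quad\text{s.t. } X\in\cL,
\end{equation}
where $\cL$ is an affine subspace of $\F_2^{N\times N}$. From $\cL$ and a
collection of random keys, we generate words $x_1,\ldots,x_n$ and labels
$f_1,\ldots,f_n\in\{\pm1\}$. We then form the penalized matrix
\begin{equation}\label{pen}
M_{ij}=\Lambda\dist(x_i,x_j)+f_if_j,
\end{equation}
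where $\dist$ is the Hamming distance and $\Lambda$ is a large slope. If
$UV^\top\in\cL$, the labels can be recovered from one linear combination of
the keys for each nonzero column of $U$. We show that the psd rank of
\eqref{pen} behaves like the fourth root of this amount of storage.

Several ingredients have earlier sources. Hrube\v{s} \cite{Hrubes}
bounded the nonnegative rank of shifted Hamming distance matrices by circuit
size, and Hrube\v{s} and Talebanfard \cite{HT} obtained a square-root saving
for linear separation of subsets of the cube. Lower bounds by rounding and
counting factorizations are due to Rothvo\ss{} \cite{Rothvoss} and, in the psd
case, to Bri\"et, Dadush and Pokutta \cite{BDP}. Hiding labels behind random
keys, so that a good solution needs few keys, is the idea of Hirahara's
NP-hardness proof for learning programs \cite{Hirahara}. Finally, our gap for
\eqref{arm} adapts the encoding by power sums and Hankel matrices from the
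recent hardness proof for the closest vector problem \cite{OpenAI}, and we
claim no novelty for that step. All statements needed from these lines of work
are proved below.

Our contributions are the following.
\begin{itemize}
\item \textbf{Determine the storage capacity of psd factorizations.} We show
that a table of $S^4$ bits can be read, a whole record at a time, at psd rank
$O(S)$ and with a polynomial penalty slope (Proposition~\ref{lookup}). This
matches the counting bound (Proposition~\ref{count}) up to a logarithmic
factor. The agreement of the two exponents is what preserves the gap.

\item \textbf{Transfer the rank gap of \eqref{arm} to \eqref{psd}.} A ratio
$\gamma$ in \eqref{arm} becomes a ratio of order $(\gamma/\log N)^{1/4}$ for
the psd rank of \eqref{pen} (Propositions~\ref{yes} and~\ref{no}).

\item \textbf{Prove polynomial inapproximability.} Unless
$\mathrm{NP}=\mathrm{ZPP}$, neither \eqref{psd} nor \eqref{reg} can be
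approximated within $n^{1/300}$ in polynomial time. This holds for symmetric
matrices with polynomially bounded integer entries (Theorem~\ref{main} and
Corollary~\ref{cor}).
\end{itemize}

Section~\ref{s2} collects notation and elementary facts. Section~\ref{s3}
establishes the gap for \eqref{arm}. Section~\ref{s4} proves the two capacity
estimates. Section~\ref{s5} presents the reduction and derives the main
theorem.

\section{Notations and Preliminaries}\label{s2}

\subsection{Notations}
We write $[n]=\{1,\ldots,n\}$, and logarithms are to base two. The symbols $I$,
$J$ and $\bm e_i$ stand for the identity matrix, the all-ones matrix and the
$i$th unit vector. For real matrices, $\langle\cdot,\cdot\rangle$ is the trace
inner product, $\|\cdot\|$ is the spectral norm, and $\preceq$ is the psd
order. For matrices over $\F_2$, we put
$\langle X,Z\rangle_2=\sum_{i,j}X_{ij}Z_{ij}\in\F_2$, and orthogonal
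complements refer to this form.

For a map $u$ on a finite set $\cD$, let $\Delta[u]$ be the matrix indexed by
$\cD\times\cD$ whose $(x,x')$ entry is $1$ if $u(x)\ne u(x')$ and $0$
otherwise. If $\cD$ is a product of finite alphabets, its Hamming distance
matrix $\dist_{\cD}$ is the sum of $\Delta[u]$ over the coordinate maps $u$. An
algorithm approximates a quantity $v\ge0$ within a factor $\varrho$ if it
returns a number in $[v,\varrho v]$.

\subsection{Preliminaries}
We begin with standard properties of the psd rank; see \cite{FGPRT,LWW}.
Statement (iii) says that the factors can be bounded without increasing their
size.

\begin{proposition}\label{basic}
The following statements hold for nonnegative matrices.
\begin{itemize}
\item[(i)] The psd rank is subadditive. It does not increase under
transposition, nonnegative scaling, or deletion and repetition of rows and
columns.
\item[(ii)] A matrix with at most $s$ distinct rows has psd rank at most $s$.
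\item[(iii)] If $\prank(M)\le s$, then $M$ has a factorization of size $s$ with
$A_i\preceq I$ and $\tr B_j=\sum_iM_{ij}$ for all $i,j$.
\item[(iv)] The identity \eqref{col} holds.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Subadditivity follows by taking direct sums of the factors. The other
claims are immediate.

(ii) By (i), assume that there are $s$ rows. Take $A_i=\bm e_i\bm e_i^\top$ and
$B_j=\operatorname{diag}(M_{1j},\ldots,M_{sj})$.

(iii) Assume $M\neq0$ and write $\sum_iA_i=CC^\top$, where $C$ has full column
rank. The range of each $A_i$ lies in that of $C$. Hence $A_i=CA_i'C^\top$ with
$A_i'\succeq0$ and $\sum_iA_i'=I$. Use the factors $A_i'$ and $C^\top B_jC$,
padded with zeros.

(iv) Let $U_i$ and $V_j$ be the $n\times n$ blocks of $U$ and $V$. Then
$\|U_iV_j^\top\|_F^2=\langle U_i^\top U_i,V_j^\top V_j\rangle$, and only the
columns that are nonzero in both $U$ and $V$ contribute. This proves ``$\le$''.
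For the converse, $\prank(M)\le n$ by (ii), so we may take the square roots of
optimal factors and pad them with zeros.
\end{proof}

The next definition keeps track of the size spent on an inequality.

\begin{definition}[\bf Domination at cost $s$]
For real matrices $P,Q$ of the same shape, we write $P\le_sQ$ if $Q-P$ is
nonnegative and $\prank(Q-P)\le s$.
\end{definition}

By Proposition~\ref{basic}, such relations can be scaled by nonnegative
numbers at no cost. They can also be added or chained, in which case the costs
add. If $u$ takes at most $s$ values, then raising the coefficient of
$\Delta[u]$ on the right-hand side costs at most $s$.

\section{Analysis of the Rank Minimization Model (\ref{arm})}\label{s3}

In this section, we construct instances of \eqref{arm} with a polynomial gap.
Let $\varphi$ be a 3-CNF formula. After repeating clauses and adding unused
variables, we assume that it has $\ell$ variables and $\ell$ clauses, where
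$\ell$ exceeds a sufficiently large absolute constant. Put
\[
k=\ell^{12},\qquad T=\ell k^2+2k,
\]
and let $q$ be the least power of two with $q\ge2\ell(k+1)(T+k)$. Let
$\F=\F_q$ and let $\K=\F(t)$ be the field of rational functions. We use Gauss's
lemma in the following form: if a monic polynomial in $\F[t][y]$ is a product
of two monic polynomials in $\K[y]$, then both belong to $\F[t][y]$.

\begin{definition}[\bf Recurrent functional]
A $\K$-linear functional $L$ on $\K[y]$ is recurrent if the ideal
$\{u:L(uv)=0\text{ for all }v\in\K[y]\}$ is nonzero. Its monic generator is
denoted by $\chi_L$, and $\deg\chi_L$ is the order of $L$.
\end{definition}

The first proposition is a truncated form of Fatou's lemma on recurrent
sequences.

\begin{proposition}\label{fatou}
Let $L$ be recurrent of order $h\le k$. If $L(y^j)$ belongs to $\F[t]$ and has
degree at most $\ell j$ for $0\le j\le T$, then $\chi_L\in\F[t][y]$.
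\end{proposition}
\begin{proof}
We may assume $h\ge1$. Define $\psi(u)=(L(u),L(uy),\ldots,L(uy^{h-1}))^\top$.
Every polynomial is congruent modulo $\chi_L$ to one of degree less than $h$,
so the kernel of $\psi$ is the ideal generated by $\chi_L$. Consequently,
$H=[\psi(1),\ldots,\psi(y^{h-1})]$ is nonsingular. Its entries lie in $\F[t]$,
and $\deg\det H\le\ell h(h-1)$.

Let $\cM_j$ be the $\F[t]$-module generated by $\psi(1),\ldots,\psi(y^j)$. Then
\[
\cM_{h-1}\subseteq\cM_h\subseteq\cdots\subseteq\cM_{T-h+1}\subseteq\F[t]^h .
\]
By the Smith normal form, $\F[t]^h/\cM_{h-1}$ has dimension $\deg\det H$ over
$\F$. There are $T-2h+2>\ell h(h-1)$ inclusions between consecutive modules
$\cM_j$ in this chain, so $\cM_{j+1}=\cM_j$ for some $j$. Thus $\psi$ vanishes
on a monic polynomial of degree $j+1$ in $\F[t][y]$. This polynomial is
divisible by $\chi_L$, and Gauss's lemma gives the claim.
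\end{proof}

Next, we define a linear system. Fix distinct
$\theta_1,\ldots,\theta_\ell\in\F$. An index $\sigma=(c,i)\in[\ell]\times[3]$
refers to the $i$th literal of clause $c$. Let $v(\sigma)$ be its variable, and
let $\xi_\sigma\in\{0,1\}$ be the value that makes it true. For each
$\sigma\in\{0\}\cup([\ell]\times[3])$, the unknown $L^\sigma$ is a $\K$-linear
functional on the polynomials of degree at most $T+k$ in $y$. Each value
$L^\sigma(y^j)$ is required to be an element of $\F[t]$ of degree at most
$\ell j$. We impose
\begin{align}
&L^0(1)=1,\qquad L^0=L^{(c,1)}+L^{(c,2)}+L^{(c,3)}\quad(c\in[\ell]),
\label{sys1}\\
&(t-\theta_{v(\sigma)})^j\ \text{divides}\ L^\sigma\big((y-\xi_\sigma)^j\big)
\quad(\sigma\ne0,\ 0\le j\le T).\label{sys2}
\end{align}
These are affine conditions over $\F$ on the coefficients of the polynomials
$L^\sigma(y^j)$. With each solution we associate the Hankel matrices
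\[
H^\sigma(t)=\big(L^\sigma(y^{i+j})\big)_{0\le i\le T,\ 0\le j\le k}.
\]

\begin{proposition}\label{hankel}
The system \eqref{sys1}--\eqref{sys2} has the following properties.
\begin{itemize}
\item[(i)] If $\varphi$ is satisfiable, then some solution satisfies
$\sum_\sigma\rank H^\sigma(\theta)\le\ell+1$ for all $\theta\in\F$.
\item[(ii)] If some solution satisfies $\rank_{\K}H^\sigma(t)\le k$ for all
$\sigma$, then $\varphi$ is satisfiable.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Choose $w\in\F[t]$ of degree less than $\ell$ such that
$(w(\theta_1),\ldots,w(\theta_\ell))$ is a satisfying assignment. Let
$L^0(u)=u(w)$. In each clause, set $L^\sigma=L^0$ for one true literal and
$L^\sigma=0$ for the other two. Then \eqref{sys1} and \eqref{sys2} hold. There
are $\ell+1$ nonzero Hankel matrices, and at $\theta$ each equals the rank-one
matrix $(w(\theta)^{i+j})_{i,j}$.

(ii) A dependence among the columns of $H^\sigma$ gives a monic
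$u_\sigma\in\K[y]$ of degree at most $k$ with $L^\sigma(u_\sigma y^i)=0$ for
$0\le i\le T$. Define $\tilde L^\sigma(u)=L^\sigma(u\bmod u_\sigma)$ on
$\K[y]$. This functional is recurrent of order at most $k$, and it agrees with
$L^\sigma$ in degrees at most $T$. Write $\chi_\sigma=\chi_{\tilde L^\sigma}$.

For a clause $c$, the functional $\tilde L^0-\sum_i\tilde L^{(c,i)}$ vanishes
in degrees at most $T$. It also vanishes on all multiples of
$\chi_0\prod_i\chi_{(c,i)}$, whose degree is at most $4k\le T$. Hence it is
zero, and therefore
\begin{equation}\label{divides}
\chi_0\ \text{divides}\ \chi_{(c,1)}\chi_{(c,2)}\chi_{(c,3)}.
\end{equation}

Fix $\sigma\ne0$, and put $\theta=\theta_{v(\sigma)}$, $\xi=\xi_\sigma$ and
$h=\deg\chi_\sigma$. The substitution $y\mapsto(y-\xi)/(t-\theta)$ is an
automorphism of $\K[y]$. Thus
$L'(u):=\tilde L^\sigma\big(u(\frac{y-\xi}{t-\theta})\big)$ is recurrent of
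order $h$, and
\[
\chi_\sigma(y)=(t-\theta)^h\,\chi_{L'}\Big(\frac{y-\xi}{t-\theta}\Big).
\]
By \eqref{sys2} and the degree bounds, Proposition~\ref{fatou} applies to $L'$.
It follows that
\begin{equation}\label{special}
\chi_\sigma\in\F[t][y]\quad\text{and}\quad
\chi_\sigma|_{t=\theta_{v(\sigma)}}=(y-\xi_\sigma)^h .
\end{equation}

Since $\tilde L^0(1)=1$, the polynomial $\chi_0$ has a monic irreducible factor
$\pi\in\K[y]$ of positive degree. By \eqref{divides}, we can select in each
clause a literal $\sigma$ such that $\pi$ divides $\chi_\sigma$. Gauss's lemma
and \eqref{special} give $\pi\in\F[t][y]$ and
$\pi|_{t=\theta_{v(\sigma)}}=(y-\xi_\sigma)^{\deg\pi}$. Hence $\xi_\sigma$ is
determined by $\pi$ and $v(\sigma)$. The selected literals are therefore
consistent, and making them true satisfies $\varphi$.
\end{proof}

\begin{theorem}\label{rankgap}
From $\varphi$ one can compute in deterministic polynomial time a nonempty
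affine subspace $\cL\subseteq\F_2^{N\times N}$ and positive integers $r,g$,
with $N\ge\ell$ and $N^{1/6}r\le g\le N$, such that
\begin{itemize}
\item[(i)] if $\varphi$ is satisfiable, then $\rank(X)\le r$ for some
$X\in\cL$;
\item[(ii)] if $\varphi$ is unsatisfiable, then $\rank(X)\ge g$ for all
$X\in\cL$.
\end{itemize}
\end{theorem}
\begin{proof}
Set
\[
N=(3\ell+1)(T+1)\,q\log q,\qquad r=(\ell+1)\,q\log q,\qquad
g=\tfrac12(k+1)\,q\log q .
\]
We have $N=O(\ell^{64}\log\ell)$ and $g/r\ge\ell^{11}/4$, which gives the stated
inequalities for large $\ell$.

For a solution of \eqref{sys1}--\eqref{sys2}, form the block diagonal matrix
with the blocks $H^\sigma(\theta)$, over all $\sigma$ and all $\theta\in\F$.
Replace each entry by the matrix of multiplication by that entry in a fixed
$\F_2$-basis of $\F$. This multiplies the rank by $\log q$. Append zero columns
to obtain a matrix of order $N$. The whole map is $\F_2$-linear, so its image
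$\cL$ is an affine subspace that can be computed by Gaussian elimination. If
the system has no solution, then $\varphi$ is unsatisfiable and we take
$\cL=\{I\}$.

Statement (i) follows from Proposition~\ref{hankel}(i). If $\varphi$ is
unsatisfiable, Proposition~\ref{hankel}(ii) shows that, for every solution,
some $H^\sigma(t)$ has a nonzero minor of order $k+1$. This minor has degree at
most $\ell(k+1)(T+k)\le q/2$. Hence $H^\sigma(\theta)$ has rank $k+1$ for at
least $q/2$ values of $\theta$, which proves (ii).
\end{proof}

\section{Model Analysis on Penalization and Counting}\label{s4}

In this section, we estimate from both sides how much information a psd
factorization of the penalized matrix \eqref{pen} can hold. Both estimates
rest on bounds for the factors.

\subsection{Penalization of bounded factors}

We first show that a bilinear term with $S^2$ summands can be absorbed at size
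$2S$. The required slope is determined by the bound on its factors.

\begin{proposition}\label{gadget}
For $x,x'$ in a finite set, let $F(x),G(x')\in\R^{S\times S}$ have spectral
norm at most $\varsigma$, where $\varsigma>0$. Let $P(x),Q(x')$ be diagonal
$0/1$ matrices with $P(x)F(x)=F(x)$ and $Q(x')G(x')=G(x')$. Then, for every
$\varepsilon>0$, the matrix with entries
\[
\frac{S\varsigma^4}{\varepsilon}\tr\big(P(x)Q(x')\big)
+2\langle F(x),G(x')\rangle+\varepsilon
\]
is nonnegative and has psd rank at most $2S$.
\end{proposition}
\begin{proof}
Let $\delta=(\varepsilon/(S\varsigma^4))^{1/2}$. Omitting the argument $x$, put
\[
A=\begin{bmatrix}\delta^{-1}P&F\\F^\top&\delta\varsigma^2I\end{bmatrix}
=\begin{bmatrix}\delta^{-1/2}P\\ \delta^{1/2}F^\top\end{bmatrix}
\begin{bmatrix}\delta^{-1/2}P\\ \delta^{1/2}F^\top\end{bmatrix}^\top
+\begin{bmatrix}0&0\\0&\delta(\varsigma^2I-F^\top F)\end{bmatrix}\succeq0 .
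\]
Define $B(x')$ in the same way from $Q(x')$ and $G(x')$. Then
$\langle A,B\rangle=\delta^{-2}\tr(PQ)+2\langle F,G\rangle
+\delta^2\varsigma^4S$, as required.
\end{proof}

Next, consider a table with $S^4/m^2$ records of $m^2$ bits each. The following
proposition dominates the change of a record by the change of its address, at
a cost linear in $S$.

\begin{proposition}\label{lookup}
Let $m$ divide $S$, let $\cA=[S]\times[S]\times[S/m]\times[S/m]$, and let
$R:\cA\to\{0,1\}^{m\times m}$ be arbitrary. For every $\varepsilon>0$,
\[
\sum_{i,j\in[m]}\Delta[R_{ij}]\ \le_{20S}\
\frac{mS^{13}}{\varepsilon}\dist_{\cA}+4\varepsilon J .
\]
\end{proposition}
\begin{proof}
For $\alpha=(a,b,c,d)$ and $\alpha'=(a',b',c',d')$, write $R'=R(\alpha')$ and
$\Gamma(\alpha,\alpha')=\langle R',R(\alpha)-R'\rangle$. Since
$\Gamma(\alpha,\alpha')+\Gamma(\alpha',\alpha)=-\|R(\alpha)-R'\|_F^2$, we have
\begin{equation}\label{sym}
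\Gamma+\Gamma^\top=-\sum_{i,j}\Delta[R_{ij}].
\end{equation}
Changing one coordinate at a time gives
$\Gamma=\Gamma_1+\Gamma_2+\Gamma_3+\Gamma_4$, with entries
\begin{align*}
\Gamma_1&=\langle R',R(a,b,c,d)-R(a,b,c',d)\rangle,&
\Gamma_2&=\langle R',R(a,b,c',d)-R(a,b,c',d')\rangle,\\
\Gamma_3&=\langle R',R(a,b,c',d')-R(a',b,c',d')\rangle,&
\Gamma_4&=\langle R',R(a',b,c',d')-R(a',b',c',d')\rangle.
\end{align*}
We write each of them as $\langle F(\alpha),G(\alpha')\rangle$ with matrices of
order $S$. In the first two cases, the matrices are partitioned into blocks of
order $m$.
\begin{itemize}
\item[(1)] The $(i,j)$ block of $F$ is $R(a,b,c,d)-R(a,b,i,d)$. The matrix $G$
equals $R'$ in block $(c',d')$ and is zero elsewhere. Block row $c$ of $F$
vanishes. Let $P$ select the other block rows, and let $Q$ select block row
$c'$.
\item[(2)] The $(i,j)$ block of $F$ is $R(a,b,j,d)-R(a,b,j,i)$. The matrix $G$
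equals $R'$ in block $(d',c')$ and is zero elsewhere. Block row $d$ of $F$
vanishes. Let $P$ select the other block rows, and let $Q$ select block row
$d'$.
\item[(3)] Take $F=\bm e_a\bm e_b^\top$ and
$G_{ij}=\langle R',R(i,j,c',d')-R(a',j,c',d')\rangle$. Row $a'$ of $G$
vanishes. Let $P=\bm e_a\bm e_a^\top$ and $Q=I-\bm e_{a'}\bm e_{a'}^\top$.
\item[(4)] Take $F=\bm e_b\bm e_a^\top$ and
$G_{ij}=\langle R',R(a',i,c',d')-R(a',b',c',d')\rangle$. Row $b'$ of $G$
vanishes. Let $P=\bm e_b\bm e_b^\top$ and $Q=I-\bm e_{b'}\bm e_{b'}^\top$.
\end{itemize}
In these four cases, the matrix with entries $\tr(P(\alpha)Q(\alpha'))$ is
$m\Delta[c]$, $m\Delta[d]$, $\Delta[a]$ and $\Delta[b]$, respectively. All
entries of $F$ and $G$ have absolute value at most $m^2$, so their spectral
norms are at most $S^3$. Put $\kappa=S^{13}/\varepsilon$. Four applications of
Proposition~\ref{gadget} give
\[
-2\Gamma\ \le_{8S}\
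\kappa\big(\Delta[a]+\Delta[b]+m\Delta[c]+m\Delta[d]\big)+4\varepsilon J .
\]
Raising the coefficients of $\Delta[a]$ and $\Delta[b]$ costs at most $2S$.
Hence $-2\Gamma\le_{10S}m\kappa\dist_{\cA}+4\varepsilon J$. Averaging this
relation with its transpose and using \eqref{sym} completes the proof.
\end{proof}

\subsection{Counting of bounded factorizations}

Conversely, a small factorization of \eqref{pen} forces the labels to follow a
rule from a short list. The argument is a variant of those in
\cite{Rothvoss,BDP}.

\begin{proposition}\label{count}
Let $\cD$ be a product of finite alphabets whose sizes sum to $D$, and let
$n,s,\Lambda$ be positive integers. There is a set $\cH$ of functions
$\cD\to\{\pm1\}$, depending only on these data, with the following properties.
\begin{itemize}
\item[(i)] $\log|\cH|\le C_0(D+s^2)^2\log(2ns\Lambda D)$ for an absolute
constant $C_0$.
\item[(ii)] Let $M$ be given by \eqref{pen} for any $x_1,\ldots,x_n\in\cD$ and
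$f\in\{\pm1\}^n$. If some nonnegative $M'$ satisfies $\|M'-M\|_F^2\le1/2$ and
$\prank(M')\le s$, then some $h\in\cH$ satisfies $h(x_i)=f_i$ for all $i$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\iota(x)\in\{0,1\}^D$ be the concatenation of the indicator vectors of the
letters of $x$. Then $\dist(x,x')=\langle\iota(x),\bm1-\iota(x')\rangle$. Put
\[
\omega=D+1+s^2,\qquad\varsigma=(n+1)(\Lambda D+2),\qquad
\eta=\frac1{8\omega\varsigma^2}.
\]
Consider the symmetric matrices $\Sigma$ of order $\omega$ whose entries are
integer multiples of $\eta$ in $[-n-1,n+1]$. We say that $\Sigma$ accepts
$(x,\epsilon)\in\cD\times\{\pm1\}$ if there is an $A\in\mathbb{S}^s_+$ such that
the vector $z=(\iota(x),\epsilon,A)\in\R^\omega$ satisfies
$zz^\top\preceq\Sigma$. Let $h_\Sigma(x)=1$ if $\Sigma$ accepts $(x,1)$, and
$h_\Sigma(x)=-1$ otherwise. Let $\cH$ consist of all the functions $h_\Sigma$.

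(i) This follows from $|\cH|\le(2(n+1)/\eta+1)^{\omega^2}$.

(ii) Take factors $A_i,B_j$ of $M'$ as in Proposition~\ref{basic}(iii), and
define
\[
z_i=\big(\iota(x_i),\,f_i,\,A_i\big),\qquad
\zeta_j=\big(\Lambda(\bm1-\iota(x_j)),\,f_j,\,-B_j\big).
\]
Then $\langle z_i,\zeta_j\rangle=M_{ij}-M'_{ij}$, and the entries of $z_i$ lie
in $[-1,1]$. Moreover, $\|B_j\|_F\le\tr B_j\le n(\Lambda D+2)$, so
$\|\zeta_j\|\le\varsigma$.

Round the entries of $\Sigma_0=\sum_iz_iz_i^\top$ down to multiples of $\eta$
and add $\omega\eta I$. The rounding error has spectral norm at most
$\omega\eta$. We obtain one of the matrices $\Sigma$ above, and it satisfies
\[
\Sigma_0\preceq\Sigma\preceq\Sigma_0+\frac1{4\varsigma^2}I .
\]
The first inequality shows that $\Sigma$ accepts every $(x_j,f_j)$. Suppose
that it also accepts $(x_j,-f_j)$, through $z=(\iota(x_j),-f_j,A)$. Then
$\langle z,\zeta_j\rangle=-1-\langle A,B_j\rangle\le-1$, and hence
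\[
1\le\langle z,\zeta_j\rangle^2\le\zeta_j^\top\Sigma\zeta_j
\le\sum_i(M_{ij}-M'_{ij})^2+\frac14\le\frac34 .
\]
This contradiction shows that $h_\Sigma(x_j)=f_j$ for all $j$.
\end{proof}

\section{Reduction Algorithm}\label{s5}

Throughout this section, $\cL=X_0+\cL_0\subseteq\F_2^{N\times N}$ is an affine
subspace with direction space $\cL_0$. The positive integers $r,g$ satisfy
$g\le N$ and $\gamma:=g/r\ge N^{1/6}$, and $N\ge10$ exceeds a sufficiently
large absolute constant.

\subsection{Construction of the penalized matrix}

\begin{algorithm}[ht]
\caption{Reduction from problem \eqref{arm} to problem \eqref{psd}}\label{alg}
\textbf{Initialization:} Let $\tau=\lceil8N^2/g\rceil$. Let $m$ and $S$ be the
least powers of two with $m^2\ge r\tau$ and $S\ge N^3$. Set
\[
\cA=[S]^2\times[S/m]^2,\quad
\cD=\cA\times\F_2^{N\times\tau}\times\F_2^{N\times N},\quad
n=2g\tau|\cA|,\quad\Lambda=S^{15}.
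\]
\textbf{Step 1:} For each address $\alpha\in\cA$, draw an independent uniform
key $K_\alpha\in\F_2^{N\times\tau}$.

\textbf{Step 2:} For each $i\in[n]$, draw $\alpha_i\in\cA$,
$Y_i\in\F_2^{N\times\tau}$ and $W_i\in\cL_0^\perp$, all independent and
uniform. Set
\[
x_i=\big(\alpha_i,\ Y_i,\ K_{\alpha_i}Y_i^\top+W_i\big)\in\cD,\qquad
f_i=(-1)^{\langle X_0,W_i\rangle_2}.
\]
\textbf{Step 3:} Output the matrix $M$ in \eqref{pen} and the number
$s_0=144S$.
\end{algorithm}

The reduction is given in Algorithm~\ref{alg}. An element $(\alpha,Y,Z)$ of
$\cD$ is regarded as a word whose letters are the four components of $\alpha$
and the bits of $Y$ and $Z$. The parameters satisfy
\begin{equation}\label{par}
8N^2\le g\tau\le9N^2,\qquad r\tau\le m^2<4r\tau,\qquad m\le6N,\qquad
\tfrac12\gamma S^4\le n\le2\gamma S^4 .
\end{equation}
In particular, $m$ divides $S$. Both $N^2+Nr\tau$ and $N^2+N\tau+r\tau$ are at
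most $10S$, and the alphabet sizes of $\cD$ sum to $D\le24S$. The algorithm
runs in time polynomial in $N$. It needs only fair coins, because the size of
every sampled set is a power of two.

For $X\in\cL$, define $\beta_X:\cD\to\F_2$ by
\begin{equation}\label{decode}
\beta_X(\alpha,Y,Z)=\langle X,Z\rangle_2+\langle X^\top K_\alpha,Y\rangle_2 .
\end{equation}
Since $\langle X,KY^\top\rangle_2=\langle X^\top K,Y\rangle_2$, we have
$\beta_X(x_i)=\langle X,W_i\rangle_2=\langle X_0,W_i\rangle_2$. Thus
$f_i=(-1)^{\beta_X(x_i)}$. Equal words therefore have equal labels, and $M$ is
always nonnegative.

\subsection{Upper bound from a column-sparse factorization}

\begin{proposition}\label{yes}
If $\rank(X)\le r$ for some $X\in\cL$, then every output of
Algorithm~\ref{alg} satisfies $\prank(M)\le144S$.
\end{proposition}
\begin{proof}
Write $X=UV^\top$ with $U,V\in\F_2^{N\times r}$, and let
$R(\alpha)=U^\top K_\alpha\in\F_2^{r\times\tau}$. This record has one row for
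each column of $U$. By \eqref{decode},
\[
\beta_X=\sum_{(i,j):\,X_{ij}=1}Z_{ij}
+\sum_{(j,l):\,V_{jl}=1}\ \sum_{h\in[\tau]}R_{lh}\,Y_{jh}\pmod 2 .
\]
There are at most $N^2+Nr\tau\le10S$ summands. Let
$\beta_0=0,\beta_1,\beta_2,\ldots$ be the partial sums, viewed as functions on
$\cD$. If the $p$th summand is $R_{lh}Y_{jh}$, then
\[
\Delta[\beta_p]\ \le_8\ \Delta[\beta_{p-1}]+\Delta[R_{lh}]+\Delta[Y_{jh}].
\]
Indeed, $\beta_p$ is a function of the three bits on the right. The difference
of the two sides is therefore nonnegative and has at most eight distinct rows.
In the same way, $\Delta[\beta_p]\le_4\Delta[\beta_{p-1}]+\Delta[Z_{ij}]$ if
the summand is $Z_{ij}$.

We add these relations, at a cost of at most $80S$. Each bit of $Z$, $Y$ and
$R$ occurs at most $N$ times, and raising all their coefficients to $N$ costs
at most $2(N^2+N\tau+r\tau)\le20S$. Hence
\[
\Delta[\beta_X]\ \le_{100S}\
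N\Big(\sum\Delta[Z_{ij}]+\sum\Delta[Y_{jh}]+\sum\Delta[R_{lh}]\Big).
\]
Arrange the $r\tau$ bits of $R(\alpha)$ in an $m\times m$ array, padded with
zeros. Proposition~\ref{lookup} with $\varepsilon=1/(8N)$ then gives
\[
2\Delta[\beta_X]\ \le_{120S}\
2N\Big(\sum\Delta[Z_{ij}]+\sum\Delta[Y_{jh}]\Big)
+16N^2mS^{13}\dist_{\cA}+J ,
\]
where $\dist_{\cA}$ is evaluated on the addresses of the two words. Both $2N$
and $16N^2mS^{13}$ are at most $\Lambda$. Raising the coefficient of every
letter to $\Lambda$ costs at most $D\le24S$. We conclude that
\[
\prank\big(\Lambda\dist_{\cD}+J-2\Delta[\beta_X]\big)\le144S .
\]
The $(x_i,x_j)$ entry of this matrix is $M_{ij}$, so
Proposition~\ref{basic}(i) completes the proof.
\end{proof}

\subsection{Lower bound in the high-rank case}

We first show that a fixed rule is very unlikely to explain the labels. The
proof uses the Fourier list bound that underlies the Goldreich--Levin theorem
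\cite{GL}.

\begin{proposition}\label{fixed}
Suppose that $\rank(X)\ge g$ for all $X\in\cL$. For every fixed
$h:\cD\to\{\pm1\}$, the probability that $h(x_i)=f_i$ for all $i\in[n]$ is at
most $2^{1-n/8}$.
\end{proposition}
\begin{proof}
Fix an address $\alpha$, and expand
\[
h(\alpha,Y,Z)=\sum_{C\in\F_2^{N\times\tau}}\ \sum_{X\in\F_2^{N\times N}}
\hat h(C,X)\,(-1)^{\langle C,Y\rangle_2+\langle X,Z\rangle_2}.
\]
For a key $K$, define the correlation
\[
\rho_\alpha(K)=\mathbb{E}_{Y,W}
\big[(-1)^{\langle X_0,W\rangle_2}\,h(\alpha,Y,KY^\top+W)\big],
\]
where $Y$ and $W$ are distributed as in Step 2. Averaging over $W$ removes all
terms with $X\notin\cL$, and averaging over $Y$ removes all terms with
$C\ne X^\top K$. Therefore
\[
\rho_\alpha(K)=\sum_{X\in\cL}\hat h(X^\top K,X).
\]
If $\rho_\alpha(K)>1/2$, then $|\hat h(X^\top K,X)|>2^{-N^2-1}$ for some
$X\in\cL$. By Parseval's identity, at most $2^{2N^2+2}$ pairs $(C,X)$ have a
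coefficient this large. For each such pair with $X\in\cL$, the equation
$X^\top K_\alpha=C$ holds with probability at most
$2^{-\tau\rank(X)}\le2^{-g\tau}$. Using \eqref{par}, we obtain
\[
\Pr\big[\rho_\alpha(K_\alpha)>1/2\big]\le2^{2N^2+2-g\tau}
\le\tfrac14\,2^{-g\tau/2}.
\]

The keys are independent. Hence the probability that
$\rho_\alpha(K_\alpha)>1/2$ for at least half of the addresses is at most
\[
2^{|\cA|}\big(\tfrac14\,2^{-g\tau/2}\big)^{|\cA|/2}=2^{-g\tau|\cA|/4}=2^{-n/8}.
\]
For any other choice of keys, the average of $\rho_\alpha(K_\alpha)$ over
$\cA$ is at most $3/4$. Conditionally on these keys, the events $h(x_i)=f_i$
are independent and each has probability at most $7/8$. They all occur with
probability at most $(7/8)^n\le2^{-n/8}$. Adding the two bounds proves the
claim.
\end{proof}

\begin{proposition}\label{no}
Suppose that $\rank(X)\ge g$ for all $X\in\cL$. With probability at least
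$1-2^{1-n/16}$, every nonnegative $M'$ with $\|M'-M\|_F^2\le1/2$ satisfies
\[
\prank(M')>c_0\,S\,(\gamma/\log N)^{1/4},
\]
where $c_0>0$ is an absolute constant.
\end{proposition}
\begin{proof}
For $S\le s\le n$, we have $D\le s^2$ and $2ns\Lambda D\le N^{O(1)}$. The set
$\cH$ of Proposition~\ref{count} then satisfies $\log|\cH|\le C_1s^4\log N$ for
an absolute constant $C_1\ge1$. Choose
\[
s=\Big\lfloor\Big(\frac n{16C_1\log N}\Big)^{1/4}\Big\rfloor .
\]
By \eqref{par}, $s\ge c_0S(\gamma/\log N)^{1/4}$. Since $\gamma\ge N^{1/6}$, we
also have $S\le s\le n$ for large $N$. Thus $|\cH|\le2^{n/16}$.

The set $\cH$ does not depend on the random choices. By
Proposition~\ref{fixed} and the union bound, the probability that some
$h\in\cH$ agrees with all the labels is at most $2^{1-n/16}$. Outside this
event, Proposition~\ref{count}(ii) gives $\prank(M')>s$ for every $M'$ in the
statement.
\end{proof}

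\subsection{Hardness of problems (\ref{psd}) and (\ref{reg})}

\begin{theorem}\label{main}
There is a randomized polynomial-time algorithm that maps a 3-CNF formula
$\varphi$ to an integer $s_0$ and a symmetric matrix
$M\in\{0,1,\ldots,n^4\}^{n\times n}$ with the following properties.
\begin{itemize}
\item[(i)] If $\varphi$ is satisfiable, then always $\prank(M)\le s_0$.
\item[(ii)] If $\varphi$ is unsatisfiable, then, with probability at least
$1-2^{1-n/16}\ge2/3$, every nonnegative $M'$ with $\|M'-M\|_F^2\le1/2$
satisfies $\prank(M')>n^{1/300}s_0$.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{rankgap} and then Algorithm~\ref{alg}. By \eqref{par}, the
entries of $M$ are at most $\Lambda D+1\le25S^{16}\le n^4$ for large $N$.
Statement (i) is Proposition~\ref{yes}.

For (ii), the inequalities $S\le2N^3$ and $N\le\gamma^6$ give
$n\le32\gamma N^{12}\le32\gamma^{73}$. The ratio of the bound in
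Proposition~\ref{no} to $s_0$ is at least
\[
\frac{c_0}{144}\Big(\frac\gamma{6\log\gamma}\Big)^{1/4}.
\]
Since $73/300<1/4$, this exceeds $n^{1/300}$ once $\gamma$ is large enough. The
padding of $\varphi$ in Section~\ref{s3} ensures this, because
$\gamma\ge N^{1/6}\ge\ell^{1/6}$.
\end{proof}

\begin{corollary}\label{cor}
Unless $\mathrm{NP}=\mathrm{ZPP}$, no deterministic polynomial-time algorithm
approximates
\begin{itemize}
\item[(i)] the psd rank \eqref{psd} within the factor $n^{1/300}$;
\item[(ii)] the optimal value of \eqref{reg}, with $\lambda=1/(4n)$, within the
factor $n^{1/300}$;
\item[(iii)] the least size of a factorization by complex Hermitian psd
matrices within the factor $\frac12n^{1/300}$.
\end{itemize}
The same holds for bounded-error randomized algorithms unless
$\mathrm{NP}=\mathrm{RP}$.
\end{corollary}
\begin{proof}
(i) Run the assumed algorithm on the matrix of Theorem~\ref{main}, and accept
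if its output is at most $n^{1/300}s_0$. Satisfiable formulas are always
accepted, and unsatisfiable ones are rejected with probability at least $2/3$.
Hence $\mathrm{NP}\subseteq\mathrm{coRP}$, which implies
$\mathrm{NP}=\mathrm{ZPP}$.

(ii) By \eqref{col}, the optimal value is the infimum of
$\|M'-M\|_F^2+\prank(M')/(2n)$ over nonnegative $M'$. It is at most $s_0/(2n)$
if $\varphi$ is satisfiable. In the event of Theorem~\ref{main}(ii), let
$s_1=\lfloor n^{1/300}s_0\rfloor+1$. Then $s_1\le\prank(M)\le n$, so the
optimal value is at least $\min\{1/2,s_1/(2n)\}=s_1/(2n)$. We conclude as
in (i).

(iii) Replacing a Hermitian matrix by its real representation doubles its
order, preserves positive semidefiniteness and doubles inner products. The
Hermitian size therefore lies between $\frac12\prank(M)$ and $\prank(M)$, and
we again conclude as in (i).

With a randomized algorithm, the same tests give
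$\mathrm{NP}\subseteq\mathrm{BPP}$, which implies $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\begin{remark}
By \cite{JSWZ}, the quantum correlation complexity of the distribution
proportional to $M$ is the logarithm of the Hermitian size, rounded up.
Corollary~\ref{cor}(iii) thus rules out computing it in polynomial time with
additive error $o(\log n)$, unless $\mathrm{NP}=\mathrm{ZPP}$. Its value never
exceeds $\lceil\log n\rceil$.
\end{remark}

\section{Conclusions}

We proved that the best polynomial-time approximation ratio for the psd rank is
$n^{\Theta(1)}$ unless $\mathrm{NP}=\mathrm{ZPP}$. The argument has three parts.
First, the rank in an affine rank minimization problem was turned into a number
of stored tables, one for each column of a factor. Second, a penalty with
polynomial slope allowed a psd factorization of size $O(S)$ to read $S^4$
stored bits. Third, bounds on the factors showed that no factorization holds
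substantially more.

Three questions remain. The reduction is randomized, and we do not know how to
base the result on $\mathrm{P}\ne\mathrm{NP}$ alone. The exponent $1/300$ has
not been optimized, and the optimal one is unknown. Finally, our matrices are
not constructed as slack matrices of polytopes, so the theorem does not decide
the approximability of the semidefinite extension complexity of a given
polytope.

\end{document}
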